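# Rigidity of Kepler billiards in the plane and in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Birkhoff–Poritsky conjecture for Kepler billiards. A convex $C^1$ planar table containing the attracting centre is either an ellipse with the centre at a focus, or has positive topological entropy and no analytic first integral at every sufficiently large energy. We also prove an entropy dichotomy in every dimension, for smooth positively curved walls on which the distance to the centre is a Morse function.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded convex domain containing $0$, with $C^1$ boundary $\Sigma$. A particle of energy $h>0$ obeys $\ddot x=-\mu x/|x|^3$, with $\mu>0$, and reflects elastically at $\Sigma$. Collisions with $0$ are regularised as usual: the particle returns along its ray. Let $X$ be the space of inward unit vectors along $\Sigma$. The billiard map $T_h$ is defined, continuous and injective on the open subset of $X$ where the next impact is transversal.

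Write $\hat x=x/|x|$. Call $\Sigma$ *focused* if $1/|x|$ is an affine function of $\hat x$ on $\Sigma$. This means that $\Sigma$ is an ellipse or a prolate ellipsoid of revolution with a focus at $0$, or a sphere centred at $0$. Focused tables are integrable at all energies, by Panov [P] and Takeuchi–Zhao [TZ1, TZ2].

**Conjecture** ([TZ1]; [BBDT, Conjecture 2]). A strictly convex planar Kepler billiard that is integrable at all energies is focused.

**Previous results.** The best planar result is due to Baranzini, Barutello, De Blasi and Terracini [BBDT]. For real-analytic strictly convex tables, they obtain symbolic dynamics at high energy unless the centre is a "focal point of the second kind". Every straight ray from such a point returns to it after two reflections. They construct an infinite-dimensional family of non-elliptic tables with such a point, and for these they have only numerical evidence of chaos.

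Zhao [Z] proves rigidity at zero energy, assuming among other things an invariant curve of 2-periodic points. In $\mathbb R^3$, De Blasi [D] proves chaos at high energy when $|x|$ has two non-antipodal nondegenerate critical points on $\Sigma$. Bolotin [Bo] gives general shadowing theorems for nondegenerate collision chains. The recent preprint [O] on the classical Birkhoff conjecture concerns free motion and is not used here.

**New results.** An *invariant graph* is a closed subset of $X$, homeomorphic to a locally finite complex of dimension at most one, that $T_h$ maps into itself wherever it is defined.

**Theorem A.** *Let $n=2$, and let $\Sigma$ be convex, $C^1$ and not focused. For every sufficiently large $h$:*

1. *$T_h^6$ has a compact invariant set that factors onto the full 2-shift. Hence $T_h$ has a compact invariant set of topological entropy at least $\frac16\log2$.*
2. *Some orbit lies in no invariant graph. In particular, $X$ is not a union of invariant circles and separatrix graphs, and every real-analytic first integral on $X$ is constant.*

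This proves the conjecture, with no exceptional position of the centre in $\Omega$ and without analyticity or strict convexity.

**Theorem B.** *Let $n\ge3$, and let $\Sigma$ be $C^\infty$ with positive definite second fundamental form. Suppose that $|x|$ is a Morse function on $\Sigma$. If $\Sigma$ is not focused, then for every sufficiently large $h$ the map $T_h$ has a compact invariant set of positive topological entropy.*

The Morse condition is $C^2$-open and holds for every non-spherical focused ellipsoid, so these ellipsoids are locally rigid. We do not know whether the condition can be dropped. Neither theorem addresses integrability confined to a neighbourhood of the grazing directions.

**Method.** We use the idea of Baranzini and Terracini's work on two-centre billiards [BT]. The length of an arc that lingers near a hyperbolic orbit splits into functions of its two endpoints. The reflection law then reduces to criticality of one limiting function. Non-constancy of that function already gives chaos, and constancy identifies the table.

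Here the splitting comes from passages near the centre, which is a hyperbolic equilibrium in Levi-Civita coordinates, and from long stays near a radial orbit. The leading limiting function can be constant on non-elliptic tables. We show that the next term, of order $1/h$, detects exactly the focused ones. The gluing uses constrained maximisation in the manner of Mather [M] in the plane, and the Conley index in higher dimensions.

## 2. Kepler arcs

Put $\varepsilon=\mu/h$ and rescale time so that $|\dot x|^2=1+\varepsilon/|x|$. *Length* means $\int\sqrt{1+\varepsilon/|x|}\,|dx|$. By the first variation formula, the gradients of the length of a Kepler arc with respect to its endpoints are minus the initial velocity and the final velocity. Stationarity of total length at an impact is therefore the reflection law.

For two points $x,y$ set
$$s=|x|+|y|,\quad d=|x-y|,\quad \Psi=s+d,\quad \chi=\tfrac12\sqrt{s^2-d^2}=\tfrac12\sqrt{|x||y|}\,|\hat x+\hat y|,$$
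$$S^\pm(x,y)=V\Big(\frac{s+d}2\Big)\pm V\Big(\frac{s-d}2\Big),\qquad V(t)=\int_0^t\sqrt{1+\varepsilon/t'}\,dt'.$$
The following is a form of Lambert's theorem.

**Lemma 1.** *Let $x=|x|e^{i\theta}$ and $y=|y|e^{i\theta'}$, with $\delta=\theta'-\theta\in(-2\pi,2\pi)$. There is a Kepler arc from $x$ to $y$, smooth in these polar coordinates, of length $S^+$ if $|\delta|\le\pi$ and $S^-$ if $|\delta|\ge\pi$. Its angular momentum has the sign of $-\delta$. The arc determines $\delta$.*

*Proof.* With $x=w^2$ and $dt=2|w|^2d\tau$, the equations become $w''=w$ and $|w'|^2-|w|^2=\varepsilon$. Put
$$w_0=\sqrt{|x|}e^{i\theta/2},\quad w_1=\sqrt{|y|}e^{i\theta'/2},\quad p=|w_1+w_0|>0,\quad q=|w_1-w_0|.$$
Define $\tau_0>0$ and $\gamma$ by $2\sqrt\varepsilon\sinh(\tau_0\pm\gamma)=p\pm q$. Then
$$w(\tau)=\frac{w_1-w_0}2\frac{\cosh\tau}{\cosh\tau_0}+\frac{w_1+w_0}2\frac{\sinh\tau}{\sinh\tau_0},\qquad|\tau|\le\tau_0,$$
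solves both equations and joins $-w_0$ to $w_1$. It is smooth in the data because $\tau_0$ is even and analytic in $q$. Its length is
$$2\int|w'|^2d\tau=\varepsilon(2\tau_0+\sinh2\tau_0\cosh2\gamma).$$
Now $(p\pm q)^2=2(s\pm d)$, and $p-q$ has the sign of $\cos(\delta/2)$. Also $V(\varepsilon\sinh^2\alpha)=\varepsilon(\alpha+\frac12\sinh2\alpha)$ for $\alpha\ge0$. This gives the stated length.

The angular momentum is $w\wedge w'=-\sqrt{|x||y|}\sin(\delta/2)/\sinh2\tau_0$. Finally, the arc determines $\pm w$, hence $w_1/w_0$, hence $\delta$. ∎

As $\varepsilon\to0$, $S^+\to s$ and $S^-\to d$ uniformly on bounded sets. For $t>0$, integration gives
$$V(t)=c_\varepsilon+v_\varepsilon(t),\qquad v_\varepsilon(t)=t+\tfrac\varepsilon2\log t+O(\varepsilon^2),$$
where $c_\varepsilon$ is a constant and $v_\varepsilon(t)$ is analytic in $(t,\varepsilon)$ up to $\varepsilon=0$. Hence, locally uniformly where $\chi>0$,
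$$S^+=2c_\varepsilon+s+\varepsilon\log\chi+O(\varepsilon^2),\qquad S^-=d+\varepsilon\log\frac{\Psi}{2\chi}+O(\varepsilon^2).\tag{1}$$
On that set $S^+-2c_\varepsilon$ is smooth in $(x,y,\varepsilon)$, and so is $S^-$ when $x\ne y$.

For a constant $P>2\max_\Sigma|x|$, put $\rho(x)=P/(2|x|)-1>0$. Expanding both sides gives
$$(P-s)^2-d^2=4|x||y|\Big(\rho(x)\rho(y)-\tfrac14|\hat x-\hat y|^2\Big).\tag{2}$$
So on $\Sigma\times\Sigma$ the last bracket has the sign of $P-\Psi$.

## 3. Proof of Theorem A

Write $\Sigma$ as $x(\theta)=r(\theta)e^{i\theta}$ and let $R=\max r$. Since $r$ is not constant, we may rotate so that $(0,\ell)$ is a component of $\{r<R\}$, with $0<\ell\le2\pi$.

For $\theta,\theta'\in[0,\ell]$, let $H_\varepsilon(\theta,\theta')$ be the length of the arc of Lemma 1 from $x(\theta)$ to $x(\theta')$, extended continuously to $|\delta|=2\pi$. It is symmetric. It converges uniformly to $H_0$, which equals $s$ for $|\delta|\le\pi$ and $d$ otherwise.

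**Lemma 2.** *(a) If $\theta'\in\{0,\ell\}$ and $|\delta|<2\pi$, then $\partial_2H_\varepsilon(\theta,\theta')$ has the sign of $\theta-\theta'$.*

*(b) Given $\kappa>0$, for small $\varepsilon$ all these arcs with $|\delta|\le2\pi-\kappa$ lie in $\Omega$ except for their endpoints, where they are transversal to $\Sigma$.*

*Proof.* (a) Since $r'(\theta')=0$, this derivative is the angular momentum.

(b) Consider a sequence of arcs with $\varepsilon\to0$. Along each, $|x|=|w|^2$ is convex in $\tau$. Away from $0$ the acceleration tends to zero. So a subsequence converges, in $C^1$ away from $0$, either to two radial segments or to a chord missing $0$.

In the second case the lift $w$ turns by less than $\pi/2$, so $\pi<|\delta|<2\pi$. The angle subtended by the chord then contains the direction of $x(0)$. If the chord lay in $\Sigma$, it would be tangent to $\Sigma$ at $x(0)$ and would contain points with $|x|>R$, which is impossible.

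By convexity, in both cases the limit lies in $\Omega$ except for its endpoints and is transversal there. The same then holds for the nearby arcs. ∎

### 3.1 The limit problem

Put $\Delta=s-H_0\ge0$. A *transition* is a finite sequence in $[0,\ell]$ whose first entry is at most $\pi$ and whose last entry is at least $\ell-\pi$. Its *cost* is
$$C=2\sum_i\big(R-r(\theta_i)\big)+\sum_i\Delta(\theta_i,\theta_{i+1}).$$

Every transition contains a *core*: either one entry in $[\ell-\pi,\pi]$, or two consecutive entries $\phi<\ell-\pi$ and $\psi>\pi$. A core is itself a transition, and all terms of $C$ are nonnegative. So the least cost $C_*$ is attained. Minimal transitions have the following structure.

- If $\ell\le\pi$, then $C_*=0$ and all entries are $0$ or $\ell$.
- If $\ell>\pi$, then $\Delta(0,\ell)>0$, so $C_*>0$. For any choice of core, a minimal transition has the form $(0,\dots,0,\text{core},\ell,\dots,\ell)$. Indeed, entries outside the core must be $0$ or $\ell$. An $\ell$ before the core, or a $0$ after it, would produce a second transition disjoint from the core.
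- No minimal transition has a step with $|\delta|=2\pi$, since for $\ell=2\pi$ we have $C_*\le2(R-r(\pi))<2R=\Delta(0,2\pi)$.

For $m\in(0,\ell)$ put $\eta=\frac12\min(m,\ell-m)$, $J_-=[0,\eta]$, $J_+=[\ell-\eta,\ell]$, and
$$N_m=J_-\times[0,m]^2\times[m,\ell]^2\times J_+.$$
Given $\theta_0\in J_-$ and $\theta_7\in J_+$, consider
$$\mathcal A_\varepsilon(\Theta)=\sum_{i=0}^6H_\varepsilon(\theta_i,\theta_{i+1}),\qquad\Theta=(\theta_1,\dots,\theta_6)\in N_m.$$
Then $\mathcal A_0=r(\theta_0)+r(\theta_7)+12R-C(\Theta)$.

Every core can be padded with $0$'s and $\ell$'s, at no cost, to give a point of $N_m$. So as $\varepsilon\to0$ the maximisers of $\mathcal A_\varepsilon$ approach the minimal transitions in $N_m$, uniformly in $\theta_0,\theta_7$. These transitions all have $\theta_1=0$ and $\theta_6=\ell$.

Call $m$ a *barrier* if, for all small $\varepsilon$ and all $\theta_0,\theta_7$, no maximiser of $\mathcal A_\varepsilon$ on $N_m$ has an entry equal to $m$.

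### 3.2 Rigidity

**Proposition 3.** *If there is no barrier, then $\Sigma$ is focused.*

*Proof.* For each $m$ take $\varepsilon_j\to0$ and maximisers $\Theta_j$ containing $m$. Pass to a subsequence along which these and the values $\theta_0,\theta_7$ converge. The limit $\Theta^m$ is a minimal transition containing $m$. In particular $\ell>\pi$.

Suppose that $\Theta^m$ and another minimal transition $\Theta'\in N_m$ have no step with $|\delta|=\pi$, and have equally many steps with $|\delta|<\pi$. Near both, (1) gives
$$\mathcal A_\varepsilon=\nu c_\varepsilon+\mathcal A_0+\varepsilon\mathcal A_1+O(\varepsilon^2)$$
with the same integer $\nu$. We have $\mathcal A_{\varepsilon_j}(\Theta_j)\ge\mathcal A_{\varepsilon_j}(\Theta')$ and $\mathcal A_0(\Theta_j)\le\mathcal A_0(\Theta')$. Therefore
$$\mathcal A_1(\Theta^m)\ge\mathcal A_1(\Theta').\tag{3}$$

*Case $\ell<2\pi$.* For $m\in(\ell-\pi,\pi)$, the core of $\Theta^m$ is $m$. Up to terms that cancel in (3),
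$$\mathcal A_1=\log\Big(\cos\frac m2\,\cos\frac{\ell-m}2\Big).$$
Applying (3) in both directions to any two such cores shows that this function is constant on $(\ell-\pi,\pi)$. That is false.

*Case $\ell=2\pi$.* The set $U=\{\phi\in(0,\pi):r'(\phi)\ne0\}$ is open and nonempty. For $\phi\in U$, the core of $\Theta^\phi$ is a pair $(\phi,\psi)$ with $\pi<\psi\le2\pi$. We have $\psi-\phi>\pi$. Otherwise $\Delta$ would vanish to first order at $(\phi,\psi)$, giving $\partial_\phi C=-2r'(\phi)\ne0$.

Near this pair $C=4R-\Psi$. So $\Psi$ has a local maximum there, with value $P:=4R-C_*>2R$. By (2), the function $\rho(\phi)\rho(\psi)-\sin^2\frac{\psi-\phi}2$ has a local minimum with value zero. Hence
$$\rho(\phi)\rho(\psi)=\sin^2\frac{\psi-\phi}2,\qquad(\log\rho)'(\phi)=-\cot\frac{\psi-\phi}2.\tag{4}$$

Up to terms that cancel in (3), formula (1) gives
$$\mathcal A_1=\log\frac{\cos(\phi/2)\cos(\psi/2)}{\cos((\psi-\phi)/2)}=-\log(1-k),\qquad k=-\tan\frac\phi2\tan\frac\psi2\in[0,1).$$
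The radii $r(\phi)$ and $r(\psi)$ have cancelled. By (3), $k$ is the same for all $\phi\in U$.

Set $\rho_k(\theta)=k\cos^2\frac\theta2+\sin^2\frac\theta2$. The second equation in (4) becomes $(\log\rho)'=(\log\rho_k)'$ on $U$. The right side has no zero in $(0,\pi)$, so $U$ is also closed in $(0,\pi)$. Thus $U=(0,\pi)$, and $\rho/\rho_k$ is constant there. Since $\rho(0)>0$, we get $k>0$.

As $\phi$ runs over $(0,\pi)$, $\psi$ runs over $(\pi,2\pi)$, and $\rho_k(\phi)\rho_k(\psi)=k\sin^2\frac{\psi-\phi}2$. By (4), $\rho/\rho_k$ is also constant on $(\pi,2\pi)$. The two constants agree by continuity at $\pi$. So $1/r$ is affine in $\cos\theta$. ∎

### 3.3 Symbolic dynamics

Since $\Sigma$ is not focused, there is a barrier $m$. Take a periodic sequence $\omega\in\{-,+\}^{\mathbb Z}$. Constrain the block $(\theta_{6j+1},\dots,\theta_{6j+6})$ to lie in

- $J_\pm^6$, if $\omega_j=\omega_{j+1}=\pm$;
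- $N_m$, if $(\omega_j,\omega_{j+1})=(-,+)$;
- $N_m$ with its order reversed, if $(\omega_j,\omega_{j+1})=(+,-)$.

Maximise the sum of $H_\varepsilon(\theta_i,\theta_{i+1})$ over one period, among periodic sequences satisfying these constraints. Each block is then maximal given its neighbours. The following statements hold for small $\varepsilon$, independently of $\omega$.

In a block $J_\pm^6$, the dependence on a single entry is $2r(\theta_i)+o(1)$, so that entry is neither $\eta$ nor $\ell-\eta$. In the other blocks no entry equals $m$, and the two outer entries are close to $0$ and $\ell$. All steps satisfy $|\delta|\le2\pi-\kappa$ for a fixed $\kappa>0$.

So the only constraints that can be active are $\theta_i\ge0$ and $\theta_i\le\ell$. At $\theta_i=0$ the partial derivative is nonpositive by maximality and nonnegative by Lemma 2(a). It therefore vanishes, and the same holds at $\ell$. The maximiser is thus a critical point. By Lemma 2(b) it is a billiard orbit.

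Consider all critical sequences in $[0,\ell]^{\mathbb Z}$ with $|\delta|\le2\pi-\kappa$ and $\theta_{6j}\in J_-\cup J_+$. They form a compact set, so their states at time $0$ form a compact $T_h^6$-invariant set $\Lambda\subset X$.

Put $\iota_j=0$ if $|\theta_{6j+6}-\theta_{6j}|\le\eta$. Otherwise this difference is at least $2\eta$, and we put $\iota_j=1$. Each arc determines its $\delta$, so $\iota$ descends to a continuous map $\Lambda\to\{0,1\}^{\mathbb Z}$ intertwining $T_h^6$ with the shift. Its image is compact, and dense by the construction above. This proves part 1.

### 3.4 Non-integrability

Let $g=T_h^6$, and take $z\in\Lambda$ whose forward code contains every finite word. Suppose that $z$ lies in an invariant graph $\Gamma$.

Subdivide $\Gamma$ so that each of the finitely many closed edges meeting $\Lambda$ lies in the domain of $g$ and carries only one value of $\iota_0$. Let $W$ be the union of the corresponding open edges. Let $E$ be the finite set of vertices in $\overline W\cup\Lambda$. Then $W$ is open and closed in $\Gamma\setminus E$.

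Put $W_j=\bigcap_{0\le i<j}g^{-i}W$. We obtain $W_{j+1}$ from $W_j$ by deleting $g^{-j}E$, which has at most $|E|$ points, and keeping some of the resulting intervals. So $W_j$ has $O(j)$ components, and each determines at most one code word of length $j$.

The orbit of $z$ is not periodic, so it eventually avoids $E$ and stays in $W$. It still displays all $2^j$ words, a contradiction.

The level sets of a non-constant analytic function on a connected surface are locally finite graphs. This proves part 2. ∎

## 4. Gluing in any dimension

Assume the hypotheses of Theorem B, write $r(x)=|x|$ on $\Sigma$, and let $\varepsilon$ be small.

The square of the gauge function of $\Omega$ has uniformly positive Hessian. Outside $\Omega$, its second derivative along Kepler orbits is therefore at least $c-O(\varepsilon)>0$. So an orbit meeting $\Omega$ enters once and leaves once, transversally, and every Kepler arc with endpoints on $\Sigma$ is a billiard arc. For non-antipodal $x,y$ we use Lemma 1 in a plane through $0,x,y$.

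### 4.1 A generating function for nearly antipodal points

For unit vectors $e,f$ define
$$B_e(x)=v_\varepsilon\Big(\frac{|x|+e\cdot x}2\Big)-\frac{|x|-e\cdot x}2=e\cdot x+\frac\varepsilon2\log\frac{|x|+e\cdot x}2+O(\varepsilon^2),$$
$$K(y,f,e,x)=B_{-f}(y)+B_e(x)+\varepsilon\log|e-f|.$$

**Lemma 4.** *Let $(y,f,e,x)$ range over a compact set on which $f$ points strictly inward at $y\in\Sigma$ and $e$ strictly outward at $x\in\Sigma$. For small $\varepsilon$, if $e\ne f$ and $K$ is critical in $(f,e)$, then there is a billiard arc from $y$ to $x$ with initial velocity $-\nabla_yK$ and final velocity $\nabla_xK$.*

*Proof.* We have $\nabla B_e=\frac12v_\varepsilon'(\hat x+e)-\frac12(\hat x-e)$, so $|\nabla B_e|^2=1+\varepsilon/|x|$. Its gradient lines are therefore Kepler orbits. Along them $|x|+e\cdot x$ increases and $|x|-e\cdot x$ does not, so their outgoing direction is $e$.

The angular momentum is $\frac12(v_\varepsilon'+1)\,x\wedge e$. So the outgoing asymptote is $q+\mathbb Re$, where $q$ is the gradient of $B_e(x)$ with respect to $e\in S^{n-1}$.

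Criticality in $e$ says that $q=\varepsilon\,(f-(f\cdot e)e)/|e-f|^2$. This vector has norm $\frac\varepsilon2\cot\frac\vartheta2$, where $\vartheta$ is the angle between $f$ and $e$. By Rutherford's formula, it gives the outgoing asymptote of the unique orbit with incoming direction $f$ and outgoing direction $e$.

By time reversal, criticality in $f$ puts $(y,-\nabla B_{-f}(y))$ on the same orbit. The two velocities are close to $f$ and $e$, so $y$ is the entry point and $x$ the exit point. ∎

### 4.2 Splitting near a radial orbit

Let $o$ be a critical point of $r$, and let $\bar o\in\Sigma$ be the point in the opposite direction. Let $\mathcal K\subset\Sigma\setminus\{\bar o\}$ be a closed ball around $o$, as large as needed.

**Lemma 5.** *For small $\varepsilon$ and every $k\ge1$, any $x,x'\in\mathcal K$ are joined by a billiard path with $k$ intermediate impacts, all within $O(\varepsilon)$ of $o$. Its length $L_k(x,x')$ is smooth, and*
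$$dL_k\to du_\varepsilon(x)+du_\varepsilon(x')\quad\text{uniformly as }k\to\infty.$$
*Here $u_\varepsilon(x)=|x|+\varepsilon\log\chi(o,x)+O(\varepsilon^2)$ is smooth in $(x,\varepsilon)$.*

*Proof.* Write $S^+=2c_\varepsilon+s+\varepsilon g$ with $g$ smooth. In a chart at $o$, the reflection equations are
$$2\,dr(y_j)=-\varepsilon\,\partial_2g(y_{j-1},y_j)-\varepsilon\,\partial_1g(y_j,y_{j+1}),\qquad y_0=x,\quad y_{k+1}=x'.$$
Since $dr$ is locally invertible, this is a fixed point problem with contraction constant $C\varepsilon$ in the supremum norm, uniformly in $k\le\infty$.

For $k=\infty$, the first entry $y_1(x,\varepsilon)=o+O(\varepsilon)$ is smooth by the implicit function theorem in $\ell^\infty$. Only neighbours interact, so the first entry for finite $k$ differs from it by $O((C\varepsilon)^{k-1})$.

Hence $\partial_1L_k\to\partial_1S^+(x,y_1(x,\varepsilon))$. This is a uniform limit of exact forms, so it equals some $du_\varepsilon$. The expansion follows from (1), and the other endpoint is symmetric. ∎

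### 4.3 Essential functions

Call a smooth function $\mathcal F$ *essential* if, for some metric, its gradient flow has a compact isolated invariant set whose Conley index has nonzero $\mathbb Z/2$-homology.

We use three standard properties of the index [C]. It is constant along a homotopy of flows with a common isolating neighbourhood. The index of a product is the smash product. The empty set has trivial index.

For a compact isolating neighbourhood $N$, the Arzelà–Ascoli theorem gives $\kappa>0$ such that
$$\text{no curve }z:\mathbb R\to N\text{ with }|\dot z-\nabla\mathcal F(z)|\le\kappa\text{ meets }\partial N.\tag{5}$$
We have three criteria.

- **(E1)** Being essential persists under perturbations that are $C^1$-small on $N$. This follows from (5).
- **(E2)** If $D$ is compact and $\min_D\mathcal F<\min_{\partial D}\mathcal F$, then $\mathcal F$ is essential. A regular sublevel set in $D$ is an isolating block with nonzero homology. The same holds for maxima.
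- **(E3)** Suppose a submersion has a smooth section consisting of nondegenerate critical points of $\mathcal F$ on the fibres. If $\mathcal F$ restricted to the section is essential, so is $\mathcal F$. Indeed, by the parametrised Morse lemma, $\mathcal F$ is near the section the sum of its restriction and a nondegenerate quadratic form on a vector bundle. The Thom isomorphism identifies the two homology indices up to a shift.

An *excursion* is an open family of configurations of impacts $x_1,\dots,x_p$, with $x_1,x_p\in\mathcal K$. We require one specified impact to stay outside a neighbourhood of $o$ that does not depend on $\varepsilon$. Each link is generated by $S^\pm$, or by $K$ with its two auxiliary directions. Let $\mathcal L$ be the sum of these generating functions.

**Proposition 6.** *For small $\varepsilon$, if $\mathcal F=u_\varepsilon(x_1)+\mathcal L+u_\varepsilon(x_p)$ is essential, then $T_h$ has a compact invariant set of positive entropy.*

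*Proof.* Take $N$ and $\kappa$ as in (5). For any $J$ and any $k_1,\dots,k_J\ge k_0$, consider on $N^J$ the cyclic sum
$$\sum_i\Big[\mathcal L(z_i)+L_{k_i}\big(x_p(z_i),x_1(z_{i+1})\big)\Big].$$
By Lemma 5, if $k_0$ is large, each partial gradient is within $\kappa$ of $\nabla\mathcal F(z_i)$, independently of $J$.

By (5), $N^J$ is isolating along the linear homotopy to $\sum\mathcal F(z_i)$. The index is nonzero by the Künneth formula. So the gradient flow has a nonempty compact invariant set, and hence a critical point. This is a periodic billiard orbit.

Divide time into $M$ slots of $p+k_0$ impacts. We may prescribe any nonempty set of slots to begin with an excursion, all other impacts being near $o$. This gives $2^M-1$ uniformly separated orbit segments of length $M(p+k_0)$. All their arcs are uniformly transversal to $\Sigma$, so these orbits lie in one compact invariant set. ∎

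## 5. Proof of Theorem B

Call the table *chaotic* if the conclusion of Theorem B holds. We show that it is chaotic or focused.

### 5.1 Reduction to the focal case

Suppose $r$ has distinct non-antipodal critical points $o,o'$. Take $p=1$. Then $\mathcal F=2u_\varepsilon$ has a nondegenerate critical point near $o'$, so the table is chaotic.

We may therefore assume that $r$ has exactly two critical points, a maximum $a$ and a minimum $b$, and that they are antipodal. Put $P=\Psi(a,b)=2(|a|+|b|)$.

Off the diagonal of $\Sigma^2$, the critical points of $\Psi$ are the triangles $0xy$ obeying the reflection law at $x$ and $y$. Apart from $(a,b)$ and $(b,a)$, they lie in
$$\mathcal O=\{(x,y):x,y\notin\{a,b\},\ \hat x\ne\pm\hat y\}.$$
With $o=a$, the function $u_\varepsilon(x)+S^-(x,y)+u_\varepsilon(y)$ tends to $\Psi$ in $C^1$ on compact subsets of $\mathcal O$. By (E1), the table is chaotic if $\Psi|_{\mathcal O}$ is essential.

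On the diagonal $\Psi<P$. So by (E2), the table is chaotic if $\max\Psi>P$.

Next suppose that $\max_y\Psi(x_0,y)<P$ for some $x_0$. Let $Y=\{d\ge\kappa\}\subset\Sigma^2$ with $\kappa$ small. Near the diagonal both partial gradients of $d$ have norm close to $1$, whereas $\max|\nabla r|<1$. So $\nabla\Psi$ points into $Y$ along $\partial Y$. Put $Y^t=Y\cap\{\Psi\ge t\}$. For regular values $t<t'$ of $\Psi$ and $\Psi|_{\partial Y}$, the pair $(Y^t,Y^{t'})$ is an index pair.

Choose such a $t'$ between $\max_y\Psi(x_0,y)$ and $P$. The sphere of antipodal pairs projects onto the first factor $\Sigma$ with degree one, while the projection of $Y^{t'}$ misses $x_0$. Hence $H_{n-1}(Y,Y^{t'})\ne0$.

By Sard's theorem and the exact sequence of a triple, repeated subdivision gives nested intervals of levels with nonzero index, shrinking to a level below $P$. Their invariant sets shrink to a set of critical points at that level, so they eventually lie in $\mathcal O$. The table is again chaotic.

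It remains to treat the *focal case*:
$$\max_y\Psi(x,y)=P\qquad\text{for every }x\in\Sigma.\tag{6}$$
The maximiser $y=\sigma(x)$ is determined by reflecting the ray $0x$ at $x$. So $\sigma$ is a smooth involution exchanging $a$ and $b$. The mixed Hessian of $d$ is invertible for a transversal chord. Hence the graph of $\sigma$ is a nondegenerate critical manifold of $\Psi$.

### 5.2 The term of order $\varepsilon$

For $o\in\{a,b\}$ and $x\ne a,b$, put
$$F_o(x)=\frac{2\,|\hat x+\hat y|}{|\hat o+\hat x|\,|\hat o+\hat y|},\qquad y=\sigma(x).$$

**Proposition 7.** *Assume (6). Let $D\subset\Sigma\setminus\{o\}$ be compact, with $\bar o\notin\partial D$. If $\sup_{D\setminus\{\bar o\}}F_o>\max_{\partial D}F_o$, the table is chaotic.*

The supremum may be approached only at $\bar o$, where (1) fails. This is why we use $K$.

*Proof.* **Step 1: the excursion.** Take three impacts $y,x,y'$ and
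$$\mathcal F=u_\varepsilon(y)+K(y,f,e,x)+K(y',f',e',x)+u_\varepsilon(y').$$
The second link is written in reversed time.

Let $\operatorname{st}$ be stereographic projection from $\hat o$. Put $\zeta=\operatorname{st}e-\operatorname{st}f$ and $\zeta'=\operatorname{st}e'-\operatorname{st}f'$. Since $|e-f|=\frac12|e-\hat o||f-\hat o||\zeta|$, we have
$$\mathcal F=\mathcal G_\varepsilon+\varepsilon\log(|\zeta||\zeta'|),\qquad\mathcal G_0=|y|-f\cdot y+(e+e')\cdot x-f'\cdot y'+|y'|.$$
Here $\mathcal G_\varepsilon$ is smooth up to $\varepsilon=0$ and across $\zeta=0$ and $\zeta'=0$.

**Step 2: reduction to $(\zeta,\zeta')$.** On $\{\zeta'=0\}$, maximising $\mathcal G_0$ over the directions gives $2|y|+\Psi(x,y')$, and these maxima are nondegenerate. So $\mathcal G_0|_{\zeta'=0}$ has the nondegenerate critical manifold
$$y=o,\quad f=-\hat o,\quad e=\hat x,\quad y'=\sigma(x),\quad e'=f'=\frac{x-y'}{|x-y'|},\qquad x\ne o.\tag{7}$$
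The inward and outward conditions of Lemma 4 hold along it.

Also $e'\ne\hat o$ along it. Otherwise
$$2P=\Psi(x,y')+\Psi(o,\bar o)\le\Psi(x,\bar o)+\Psi(o,y'),$$
as one sees by bounding the two chords on the right below by their components along $\hat o$. By (6), this would force $x=\sigma(\bar o)=o$.

On (7), $\zeta=\operatorname{st}\hat x$ is a global coordinate. So its points are nondegenerate critical points of $\mathcal G_0$ on the fibres of $(\zeta,\zeta')$. The same holds with primed and unprimed variables exchanged, and the two families agree over $(0,0)$.

The implicit function theorem extends them to a smooth section of fibrewise nondegenerate critical points of $\mathcal G_\varepsilon$. It is defined for small $\varepsilon$, with $|\zeta|,|\zeta'|$ below any given bound and $\min(|\zeta|,|\zeta'|)$ small. Write the critical value as
$$\Phi_\varepsilon(\zeta,\zeta')=\Phi_0+\varepsilon\Phi_1+O(\varepsilon^2).$$
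Since $\Phi_0=2|o|+P$ when $\zeta=0$ or $\zeta'=0$, Hadamard's lemma gives a smooth matrix $M$ with
$$\Phi_0=2|o|+P-\langle M(\zeta,\zeta')\zeta,\zeta'\rangle.$$

**Step 3: the coefficients.** We claim that, for $\zeta=\operatorname{st}\hat x\ne0$,
$$\frac{|M(\zeta,0)\zeta|}{|\zeta|}\exp\big(-\Phi_1(\zeta,0)\big)=c\,F_o(x)\tag{8}$$
with a constant $c>0$.

At the point (7), let $\varpi$ be the distance from $0$ to the line $xy'$. Put $A=|x|+e'\cdot x$ and $A'=|y'|-e'\cdot y'$. Differentiating $\mathcal G_\varepsilon$ in $e'$ and in $\varepsilon$ gives
$$|M(\zeta,0)\zeta|=\tfrac12|e'-\hat o|^2\varpi,$$
$$\exp\Phi_1=\text{const}\cdot\sqrt{|x|}\,|\hat x-\hat o|\,\chi(o,y')\sqrt{AA'}\,|e'-\hat o|^2.$$
For the pair $(x,y')$ we have $s+d=A+A'$ and $s-d=\varpi^2(1/A+1/A')$. Hence $\varpi/\sqrt{AA'}=2\chi(x,y')/P$. Also $|\zeta||\hat x-\hat o|=|\hat x+\hat o|$. So the left side of (8) is a constant multiple of $\chi(x,y')/(\chi(o,x)\chi(o,y'))$, which proves (8).

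**Step 4: rescaling.** Write $\zeta=\alpha\omega$ and $\zeta'=\alpha'\omega'$, with $\alpha,\alpha'>0$ and unit vectors $\omega,\omega'$. Use the coordinates $\tau=\alpha-\alpha'$ and $t=\alpha\alpha'/\varepsilon$, so that
$$\alpha,\alpha'=\tfrac12\big(\sqrt{\tau^2+4\varepsilon t}\pm\tau\big).$$
Put $\tau_\pm=\max(\pm\tau,0)$. For $t$ in a compact subset of $(0,\infty)$, the differences $\alpha-\tau_+$ and $\alpha'-\tau_-$ are $O(\sqrt\varepsilon)$ uniformly in $\tau$. So are their first two $t$-derivatives.

Consequently, up to an additive constant, $\mathcal F/\varepsilon$ on the section converges locally uniformly, with two $t$-derivatives, to
$$-t\beta+\log t+\Phi_1(\tau_+\omega,\tau_-\omega'),\qquad\beta=\langle M(\tau_+\omega,\tau_-\omega')\omega,\omega'\rangle.\tag{9}$$
Define the continuous function $W=\beta\exp(-\Phi_1)$ of $(\tau,\omega,\omega')$. Where $W>0$, the function (9) has a nondegenerate maximum in $t$ at $1/\beta$, with value $-1-\log W$.

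Let $\tilde D$ be the compact set on which $\tau_+\omega+\tau_-\omega'=\operatorname{st}\hat x$ for some $x\in D$. Its boundary lies over $\partial D$, where $\tau\ne0$. For $\tau>0$, (8) says that $\max_{\omega'}W=cF_o(x)$. The symmetric statement holds for $\tau<0$.

So we can choose $w>0$ with $\max_{\partial\tilde D}W<w<\max_{\tilde D}W$. Put $D'=\tilde D\cap\{W\ge w\}$. Then $W=w$ on $\partial D'$.

For small $\varepsilon$, the nondegenerate maximum in $t$ persists near $D'$, and its value converges uniformly to $-1-\log W$. By (E2), this reduced function is essential. Applying (E3) twice shows that $\mathcal F$ is essential. The impact $x$ stays near $D$, hence away from $o$, so Proposition 6 applies. ∎

### 5.3 Rigidity

Assume (6), and that the table is not chaotic. Let $\xi$ and $\eta$ be the stereographic coordinates of the directions of $x$ and $\sigma(x)$, projected from $\hat b$. Thus $a$ corresponds to $\xi=0$. The chordal distance formula gives
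$$F_a^2=1+2\,\xi\cdot\eta+|\xi|^2|\eta|^2,\qquad F_b=\frac{F_a}{|\xi||\eta|}.\tag{10}$$

Put $\varphi(\xi)=\frac12\log\big((1+|\xi|^2)\rho\big)$. By (2) and (6), $\varphi(\xi)+\varphi(\xi')\ge\log|\xi-\xi'|$, with equality at $\xi'=\eta$. Hence
$$\nabla\varphi(\xi)=\frac{\xi-\eta}{|\xi-\eta|^2}.\tag{11}$$

Since $a$ is a nondegenerate minimum of $\rho$, we have $\nabla\varphi=Q\xi+O(|\xi|^2)$ with $Q$ symmetric and $Q>I$. By (11), $\eta/|\eta|^2=-Q\xi+O(|\xi|^2)$. So, as $\xi\to0$,
$$F_a=\frac{|Q\xi-\xi|}{|Q\xi|}+o(1),\qquad F_b=\frac{|Q\xi-\xi|}{|\xi|}+o(1).$$
Let $1/k$ be the largest eigenvalue of $Q$. The upper limits of $F_a$ and $F_b$ at $a$ are then $1-k$ and $1/k-1$. They are the same at $b$, because $F_o\circ\sigma=F_o$.

If $F_a>1-k$ somewhere, a suitable superlevel set of $F_a$ is compact in $\Sigma\setminus\{a,b\}$, and Proposition 7 gives chaos. Therefore $F_a\le1-k$. By (10), $F_a\ge|1+\xi\cdot\eta|$. Hence
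$$|\xi||\eta|\ge-\xi\cdot\eta\ge k,\qquad F_b\le1/k-1.\tag{12}$$
Equality in the last inequality forces $\eta=-k\xi/|\xi|^2$.

Define
$$G=\varphi-\tfrac12\log(k+|\xi|^2)=\tfrac12\log\frac{\rho}{1-\frac12(1-k)(1+\hat a\cdot\hat x)}.$$
This function is smooth on all of $\Sigma$. By (11), $dG=0$ wherever $F_b=1/k-1$. Moreover, (11), (12) and the Cauchy–Schwarz inequality give
$$\xi\cdot\nabla\varphi=\frac{\xi\cdot(\xi-\eta)}{|\xi-\eta|^2}\le\frac{|\xi|^2}{\xi\cdot(\xi-\eta)}\le\frac{|\xi|^2}{|\xi|^2+k}.$$
So $G$ is nonincreasing along every meridian from $a$ to $b$.

Suppose that $G(a)>G(b)$. Choose a regular value $g$ between them and let $D=\{G\ge g\}$. On $\partial D$ we have $dG\ne0$, so $F_b<1/k-1$ there. But $a$ is interior to $D$, so $\sup_{D\setminus\{a\}}F_b=1/k-1$. Proposition 7 with $o=b$ gives chaos, a contradiction.

Hence $G(a)=G(b)$, and $G$ is constant by monotonicity. So $\rho$, and with it $1/|x|$, is affine in $\hat x$. The wall is focused. ∎
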